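\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\arr}{\longrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\alb}{\mathsf{X}}
\newcommand{\bim}{\mathfrak{B}}
\newcommand{\cov}{\mathfrak{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CAT}{CAT}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
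\newtheorem{example}[theorem]{Example}

\title{Hyperbolic covers of self-similar groups and topological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove, for every $d\ge 1$, that the limit space of a finitely generated contracting self-similar group has dimension at most $d$ if and only if the group is covered by a contracting Gromov hyperbolic group of asymptotic dimension at most $d$. The cover can be chosen to act properly and co-compactly on a cube complex of dimension at most $d$ with a $\CAT(-1)$ metric. The statement remains true if hyperbolic covers are replaced by arbitrary contracting covers of virtual cohomological dimension at most $d$. The case $d=1$ is the theorem of Nekrashevych on virtually free covers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group $G$ acting on the tree $\alb^*$ of words over a finite alphabet is \emph{self-similar} if, together with an element $g$, it contains the \emph{sections} $g|_v$ defined by
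\[g(vw)=g(v)g|_v(w).\]
It is \emph{contracting} if there is one finite set containing the sections of every element in all sufficiently long words. A contracting group has a compact \emph{limit space} $\J_G$. For the iterated monodromy group of an expanding self-covering this is the space on which the covering acts, see~\cite{nek:book}.

The recursion that computes the sections often makes sense on a larger group $H$, which maps onto $G$ and acts on the tree non-faithfully. We call $H$ a \emph{cover} of $G$. For example, $(\Z/2\Z)*(\Z/2\Z)^2$ is a contracting cover of the Grigorchuk group. A contracting cover has the same limit space as $G$. Every finitely generated contracting group has a finitely presented contracting cover, and such covers are a standard tool, see~\cite{nek:book,bartholdi,bgh}.

V.~Nekrashevych~\cite{nek:dim} described $\dim\J_G$ in terms of contracting models, of the groupoid of germs, and of the orbital graphs. In dimension one he found an algebraic description: the limit space is one-dimensional exactly when the group has a virtually free contracting cover~\cite[Theorem~4.4]{nek:dim}. We extend this theorem to all dimensions.

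Our main result is Theorem~\ref{th:main}. It implies that, whenever $\dim\J_G\ge 1$,
\[\dim\J_G=\min_H\asdim H=1+\min_H\dim\partial H,\]
where $H$ runs over the \emph{Gromov hyperbolic} contracting covers of $G$. The same number is the least virtual cohomological dimension of a contracting cover, hyperbolic or not. All these minima are attained by one group, which acts properly and co-compactly on a $\CAT(0)$ cube complex of dimension $\dim\J_G$. The analogy with the formula $\asdim H=1+\dim\partial H$ of S.~Buyalo and N.~Lebedeva~\cite{bl}, noted in~\cite{nek:dim}, thus becomes an equality.

In particular, every finitely generated contracting group has a hyperbolic contracting cover. We have not found this statement in the literature even without a bound on the dimension. In~\cite{bartholdi}, for instance, non-positive curvature of a cover appears as a hypothesis.

The virtually free cover in~\cite{nek:dim} is the fundamental group of a graph of groups modeling an iterate of the limit dynamical system. In higher dimensions the fundamental group of a model need not be hyperbolic. Already for the doubling map of the two-dimensional torus every hyperbolic cover has to acquire torsion (Example~\ref{ex:torsion}). Our construction adds finite isotropy groups to a model in two steps.

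First we build a model of optimal dimension whose structure maps are simplicial and eventually send every finite set into one simplex (Theorem~\ref{th:model}). It is a variant of the nerve construction of~\cite{nek:models} and~\cite[Theorem~3.1]{nek:dim}, and it does not require passing to an iterate. The absorption of small sets by large ones used in its proof is a familiar device, see~\cite{bl}.

Then we hyperbolize the model (Theorem~\ref{th:hyperbolization}). The classical procedures~\cite{gromov:hyp,cd} are functorial for embeddings, whereas our maps collapse simplices, so we need a procedure that is functorial for all simplicial maps. The use of finite groups with retractions for this purpose is inspired by T.~Januszkiewicz and J.~\'Swi\k{a}tkowski~\cite{js} and by~\cite{abjlms}. The finite groups themselves are obtained by adapting a construction of M.~Otto~\cite{otto}.

The opposite inequality is Theorem~\ref{th:lower}. A group of virtual cohomological dimension $d$ need not have a $d$-dimensional classifying space for proper actions~\cite{lp}. So the retraction argument of~\cite{nek:dim} is replaced by a cohomological one.

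Two questions are left open. We prove $\dim\J_H\le\asdim H$ for contracting groups with a co-compact classifying space for proper actions, and we do not decide whether this assumption is needed. We also do not prove that the hyperbolic cover of a self-replicating group can be chosen self-replicating.

The paper ends with a few examples.

\section{Basic definitions and results}

We use the notation of~\cite{nek:book,nek:dim}. All self-similar groups are assumed to be finitely generated. They are not assumed to be faithful.

\subsection{Self-similar groups and their covers}

A \emph{self-similar group} is a pair $(G,\bim)$, where $\bim$ is a set with commuting left and right actions of $G$, and the right action is free with finitely many orbits. A \emph{basis} $\alb\subset\bim$ is a transversal for the right orbits. We abbreviate the tensor power $\bim^{\otimes n}$ to $\bim^n$, so that $\bim^0=G$. The set of words $\alb^n$ is a basis of $\bim^n$. The equality
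\[g\cdot v=g(v)\cdot g|_v\]
defines the action of $G$ on $\alb^*$ and the sections. The group is \emph{contracting} if there is a finite set $\mathcal N\subset G$ such that, for every $g\in G$, we have $g|_v\in\mathcal N$ for all but finitely many $v\in\alb^*$. This property does not depend on the basis.

\begin{defi}
A \emph{cover} of $(G,\bim)$ is a self-similar group $(H,\cov)$ with an epimorphism $p:H\arr G$ and a map $p:\cov\arr\bim$ that satisfies $p(h_1\cdot z\cdot h_2)=p(h_1)\cdot p(z)\cdot p(h_2)$ and induces a bijection $\cov/H\arr\bim/G$.
\end{defi}

A basis of $\cov$ projects bijectively onto a basis of $\bim$, and we identify the two. Then $h(v)=p(h)(v)$ and $p(h|_v)=p(h)|_v$. So if $G$ acts faithfully on $\alb^*$, it is the faithful quotient of $H$. Covers are called overgroups in~\cite{nek:dim}.

\subsection{Limit spaces}

Let $(G,\bim)$ be contracting. The \emph{limit space} $\J_G$ is the quotient of the space of sequences $\ldots x_2x_1$ over $\alb$ in which $\ldots x_2x_1$ and $\ldots y_2y_1$ are identified if $g_n(x_n\ldots x_1)=y_n\ldots y_1$ for some sequence $g_n\in G$ taking finitely many values. Such sequences can be projected from a cover and lifted to it. Hence
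\begin{equation}\label{eq:samelimit}
\J_H=\J_G\quad\text{for every contracting cover $H$ of $G$.}
\end{equation}

We need the following properties of the \emph{limit $G$-space} $\X=\X_G$, see~\cite[Chapter~3]{nek:book} and~\cite[Section~2]{nek:dim}.

\begin{enumerate}
\item[(L1)] $\X$ is a locally compact metric space with a proper co-compact right action of $G$ by isometries. The quotient $\X/G$ is $\J_G$. It is compact, metrizable and finite-dimensional.
\item[(L2)] There are continuous maps $\xi\mapsto\xi\otimes x$ of $\X$, for $x\in\bim$, such that $(\xi\cdot g)\otimes x=\xi\otimes(g\cdot x)$ and $\xi\otimes(x\cdot g)=(\xi\otimes x)\cdot g$. They induce a homeomorphism from $(\X\times\bim)/\bigl((\xi\cdot g,x)\sim(\xi,g\cdot x)\bigr)$ to $\X$.
\item[(L3)] If $C\subset\X$ is compact, then $\sup_{v\in\bim^n}\diam(C\otimes v)\to 0$ as $n\to\infty$.
\end{enumerate}

Here $\xi\otimes v$, for $v\in\bim^n$, is defined by iteration, and (L2) holds for $\bim^n$ as well. In particular, $\X=\X\otimes\bim^n$, and $O\otimes\bim^n$ is open for every open invariant set $O$. We also get a cancellation rule.

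\begin{lemma}\label{lem:cancel}
Let $A,A'\subset\X$, $u\in\bim^l$, $v\in\bim^n$, and $l\le n$. If $A'\otimes v$ meets $A\otimes u$, then $v=v_1\otimes u$ for some $v_1\in\bim^{n-l}$ such that $A'\otimes v_1$ meets $A$.
\end{lemma}

\begin{proof}
Write $v=v'\otimes v''$ with $v''\in\bim^l$. If $\xi'\otimes v=\xi\otimes u$, then by (L2) there is $g\in G$ with $\xi=(\xi'\otimes v')\cdot g$ and $v''=g\cdot u$. Take $v_1=v'\cdot g$.
\end{proof}

\subsection{Dimension of spaces and groups}

We use the following classical facts about a compact metric space $J$, see~\cite{hw,ostrand}.
\begin{itemize}
\item If $\dim J\le k$, then every open cover has a finite closed refinement that is a union of $k+1$ families of pairwise disjoint sets.
\item If $J$ has finite closed covers of order at most $k+1$ and arbitrarily small mesh, then $\dim J\le k$.
\item A finite union of closed sets of dimension at most $k$ has dimension at most $k$.
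\item (Alexandroff's theorem.) If $\dim J<\infty$ and $\check H^k(J,A;\Z)=0$ for all closed $A\subset J$ and all $k>d$, then $\dim J\le d$.
\end{itemize}

We write $\asdim H$ for the asymptotic dimension of a group $H$, and $\vcd H$ for its virtual cohomological dimension. The inequality $\vcd H\le d$ includes the assumption that $H$ is virtually torsion-free.

A \emph{classifying space for proper actions} of $H$ is an $H$-CW complex $E$ with finite stabilizers in which the fixed set of every finite subgroup is contractible. It can be chosen finite-dimensional if $\vcd H<\infty$, see~\cite[Section~VIII.11]{brown}. It can be chosen co-compact if $H$ is hyperbolic~\cite{ms}.

\begin{theorem}[\cite{sjg,holm}]\label{th:gorenstein}
Let $E$ be a finite-dimensional classifying space for proper actions of $H$, and let $C_*(E)$ be its cellular chain complex. Suppose that $H^k(H;P)=0$ for all $k>d$ and all free $\Z H$-modules $P$. Then $H^k(\Hom_H(C_*(E),M))=0$ for all $k>d$ and all $\Z H$-modules $M$.
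\end{theorem}

Indeed, $\Hom_H(C_*(E),M)$ computes the cohomology of $H$ relative to the family of finite subgroups. The corresponding dimension is finite, so by~\cite[Theorem~3.11]{sjg} it equals the Gorenstein cohomological dimension. By~\cite[Theorem~2.20]{holm}, the latter is the largest $k$ such that $H^k(H;P)\ne0$ for some projective module $P$.

\section{Simplicial models}

In this section $(G,\bim)$ is a contracting group and $\X$ is its limit $G$-space. Simplicial maps are allowed to collapse simplices. We say that a complex \emph{has flag links} if the link of every non-empty simplex is a flag complex.

\begin{theorem}\label{th:model}
Suppose that $d\ge1$ and $\dim\J_G\le d$. Then there exist a connected locally finite simplicial complex $K$ of dimension at most $d$ with flag links, a proper co-compact simplicial action of $G$ on $K$, and simplicial maps $I_x:K\arr K$, for $x\in\bim$, with the following properties.
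\begin{enumerate}
\item $I_{g_1\cdot x\cdot g_2}(u)=I_x(u\cdot g_1)\cdot g_2$ for all $g_1,g_2\in G$, $x\in\bim$ and $u\in K$.
\item For every finite set $F$ of vertices and all sufficiently large $n$, the set $I_v(F)$ is contained in a simplex for every $v\in\bim^n$.
\end{enumerate}
Here $I_{x_1\otimes\cdots\otimes x_n}=I_{x_n}\circ\cdots\circ I_{x_1}$.
\end{theorem}

\subsection{Packings}

\begin{defi}
A \emph{packing} is a $G$-invariant family of pairwise disjoint non-empty compact subsets of $\X$ that consists of finitely many $G$-orbits.
\end{defi}

Packings are locally finite, since the action is proper. Given finitely many packings, the distances between their disjoint members have a positive lower bound. If $\V$ is a packing, then so is
\[\V\otimes\bim^n=\{V\otimes v\;:\;V\in\V,\ v\in\bim^n\},\]
by Lemma~\ref{lem:cancel} for $l=n$. Its mesh tends to zero as $n\to\infty$, by (L3).

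\begin{lemma}\label{lem:dim}
Let $Z\subset\X$ be closed and invariant.
\begin{enumerate}
\item If $\dim Z/G\le k$, then there are $k+1$ packings such that the interiors of their members cover $Z$.
\item If $Z$ can be covered by $k$ packings of arbitrarily small mesh, then $\dim Z/G\le k-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every point of $\X$ is the center of a compact ball $U$ such that each translate of $U$ is equal to $U$ or disjoint from it. The images of the interiors of these balls form an open cover of $\J_G$. Refine it on $Z/G$ by $k+1$ finite families of disjoint closed sets. Replace the sets by small closed neighborhoods in $\J_G$, keeping both the disjointness and the refinement property. For each resulting set $A$, choose a ball $U$ whose image contains $A$, and take all translates of the preimage of $A$ in $U$. They are disjoint, and their union is the full preimage of $A$. We get $k+1$ packings. A point lying over the interior of $A$ is interior to one of the translates, by local finiteness.

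(2) A packing projects to a finite family of disjoint closed subsets of $\J_G$. So $Z/G$ has closed covers of order at most $k$ and arbitrarily small mesh.
\end{proof}

\begin{lemma}\label{lem:nest}
For every packing $\V$ there exist $m\ge1$ and a packing $\W$ such that every member of $\V$ lies in a member of $\W$, and the following holds. If $W,W'\in\W$, $n\ge1$, $v\in\bim^{mn}$, and $W'\otimes v$ meets $W$, then $W'\otimes v\subset W$.
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ such that the closed $2\epsilon$-neighborhoods $\hat V$ of the sets $V\in\V$ form a packing. Choose $m$ such that $\diam(\hat V\otimes v)\le\epsilon$ for all $V\in\V$ and $v\in\bim^n$ with $n\ge m$. Let $V,V'\in\V$ and $v\in\bigcup_{n\ge1}\bim^{mn}$. We say that $(V',v)$ is \emph{attached} to $V$ if $\hat V'\otimes v$ meets $V$. Put
\[W_0(V)=V,\qquad W_{j+1}(V)=V\cup\bigcup_{(V',v)\text{ attached to }V}W_j(V')\otimes v,\]
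and let $W(V)$ be the closure of $\bigcup_jW_j(V)$. By induction, $W_j(V)$ lies in the closed $\epsilon$-neighborhood of $V$, and hence so does $W(V)$. The construction is equivariant, so the sets $W(V)$ form a packing $\W$. We have
\begin{equation}\label{eq:W}
W(V)=V\cup\bigcup_{(V',v)\text{ attached to }V}W(V')\otimes v.
\end{equation}
Indeed, the right-hand side lies in $W(V)$ by continuity, and it contains every $W_j(V)$. It is closed, because each $\bim^{mn}$ contributes only finitely many different sets, and for large $n$ these lie in an arbitrarily small neighborhood of $V$.

Suppose that $W(V')\otimes v$ meets $W(V)$, where $v\in\bim^{mn}$. We prove the inclusion by induction on $n$. It follows from~\eqref{eq:W} if $(V',v)$ is attached to $V$, so assume that it is not. Then $W(V')\otimes v$ meets $W(V'')\otimes u$ for some pair $(V'',u)$ attached to $V$, with $u\in\bim^{ml}$ and $l\ge1$.

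If $l>n$, then by Lemma~\ref{lem:cancel} we have $u=u_1\otimes v$, where $W(V'')\otimes u_1$ meets $W(V')$. The set $\hat V''\otimes u_1$ has diameter at most $\epsilon$, so it lies in $\hat V'$. Therefore $\hat V'\otimes v$ contains $\hat V''\otimes u$ and meets $V$, contrary to our assumption.

So $l\le n$, and $v=v_1\otimes u$, where $W(V')\otimes v_1$ meets $W(V'')$. Then $W(V')\otimes v_1\subset W(V'')$. For $l=n$ this holds because $\W$ is a packing, and for $l<n$ it holds by induction. Hence $W(V')\otimes v\subset W(V'')\otimes u\subset W(V)$.
\end{proof}

The next lemma passes from $\bim^m$ back to $\bim$.

\begin{lemma}\label{lem:onecolor}
Let $\V$ be a packing, and let $O_0$ be the union of the interiors of its members. There exist $m\ge1$, an open invariant set $\Omega$ with $\Omega\otimes\bim\subset\Omega$, and packings $\PP_1\subset\PP_2\subset\cdots$ with the following properties.
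\begin{enumerate}
\item Every point of $\Omega$ is interior to a member of some $\PP_N$.
\item Let $\delta>0$, and let $N$ be sufficiently large. Then for all $P\in\PP_N$ and $x\in\bim$, either $P\otimes x$ lies in a member of $\PP_N$, or $\diam(P\otimes x)<\delta$.
\item $\X\setminus\Omega$ is a union of closed invariant sets $R_0,\ldots,R_{m-1}$ such that $R_i$ is disjoint from $O_0\otimes\bim^{mn-i}$ for all $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $m$ and $\W$ from Lemma~\ref{lem:nest}. Call the members of $\W\otimes\bim^{mn}$ \emph{sets of level $n$}. By Lemmas~\ref{lem:cancel} and~\ref{lem:nest}, if two such sets intersect, then the one of higher level lies in the other, and they are equal if the levels agree. So the maximal sets among those of level at most $N$ form a packing $\W_N$. Every set of level at most $N$ lies in a member of $\W_N$, and $\W_N\subset\W_{N+1}$.

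Write $\xi\sim_N\eta$ if, for every $0\le i<m$ and every $v\in\bim^i$, the points $\xi\otimes v$ and $\eta\otimes v$ lie in a common member of $\W_N$. This is a $G$-invariant equivalence relation on a subset of $\X$. Let $\PP_N$ be the set of its classes. It suffices to test $v\in\alb^i$. Therefore each class is a closed subset of a member of $\W_N$, and by local finiteness each member contains finitely many classes. So $\PP_N$ is a packing, and $\PP_N\subset\PP_{N+1}$.

Let $P\in\PP_N$ lie in $W\in\W_N$, and let $x\in\bim$. Suppose that $W$ has level less than $N$. We claim that $P\otimes x\otimes v$ lies in one member of $\W_N$ for every $v\in\bim^i$ with $i<m$. For $i<m-1$ this follows from the definition of $P$. For $i=m-1$ it holds because $W\otimes x\otimes v$ has level at most $N$. So $P\otimes x$ lies in a member of $\PP_N$. If $W$ has level $N$, then $P\otimes x$ lies in a member of $\W\otimes\bim^{mN+1}$, which is small for large $N$. This proves (2).

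Consider the open invariant set $O=\bigcup_{n\ge0}O_0\otimes\bim^{mn}$, and put
\[R_i=\{\xi\;:\;\xi\otimes v\notin O\text{ for some }v\in\bim^i\},\qquad\Omega=\X\setminus(R_0\cup\cdots\cup R_{m-1}).\]
The sets $R_i$ are invariant. They are closed, since again it suffices to test $v\in\alb^i$. Property (3) is immediate, and $\Omega\otimes\bim\subset\Omega$ follows from $O\otimes\bim^m\subset O$.

The open set $O_0\otimes\bim^{mn}$ is covered by $\W_N$ for $N\ge n$. So every point of $O$ is interior to a member of $\W_N$ for large $N$. For $\xi\in\Omega$, apply this to the finitely many points $\xi\otimes v$ with $v\in\alb^i$, $i<m$. We get (1).
\end{proof}

\subsection{Construction of the model}

\begin{proof}[Proof of Theorem~\ref{th:model}]
We construct closed invariant sets $\X=Z_0\supset Z_1\supset\cdots\supset Z_{d+1}$ such that
\[(\X\setminus Z_j)\otimes\bim\subset\X\setminus Z_j,\qquad\dim Z_j/G\le d-j.\]
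Given $Z_j$, put $k=d-j$, and choose packings $\V_0,\ldots,\V_k$ for $Z_j$ as in Lemma~\ref{lem:dim}(1). Apply Lemma~\ref{lem:onecolor} to $\V_0$. Denote the resulting open set by $\Omega_j$ and the resulting packings by $\PP^j_N$. Put $Z_{j+1}=Z_j\setminus\Omega_j$. Its complement is invariant under $\otimes\bim$.

To bound the dimension, let $\xi\in Z_j\cap R_i$ and $n\ge1$, and write $\xi=\eta\otimes u$ with $u\in\bim^{mn-i}$. Then $\eta\in Z_j$ and $\eta\notin O_0$, so $\eta$ lies in a member of one of $\V_1,\ldots,\V_k$. Thus $Z_j\cap R_i$ is covered by the $k$ packings $\V_s\otimes\bim^{mn-i}$, $1\le s\le k$, for every $n$. By Lemma~\ref{lem:dim}(2), its image in $\J_G$ has dimension at most $k-1$. The set $Z_{j+1}$ is the union of the closed sets $Z_j\cap R_i$, so $\dim Z_{j+1}/G\le k-1$.

In particular, $Z_{d+1}$ is empty, and $\X=\Omega_0\cup\cdots\cup\Omega_d$. By co-compactness, there is $N_0$ such that the interiors of the members of $\PP^0_{N_0},\ldots,\PP^d_{N_0}$ cover $\X$. Let $\delta$ be a Lebesgue number of this invariant cover. Take $N\ge N_0$ so large that Lemma~\ref{lem:onecolor}(2) holds for this $\delta$ and all $j$. Let $\U$ be the disjoint union of $\PP^0_N,\ldots,\PP^d_N$, and give the members of $\PP^j_N$ the color $j$.

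For all $U\in\U$ and $x\in\bim$, the set $U\otimes x$ lies in a member of $\U$. At most one member of each color contains it. Define $I_x(U)$ to be the one of least color. These maps satisfy (1), and $U\otimes v\subset I_v(U)$ for all $v$.

Let $K_0$ be the flag complex with vertex set $\U$ in which two vertices are adjacent if they intersect. Adjacent vertices have different colors, so $\dim K_0\le d$. The complex is locally finite, the action of $G$ is proper and co-compact, and the maps $I_x$ are simplicial.

Let $F\subset\U$ be finite. For large $n$ and all $v\in\bim^n$, the diameter of $(\bigcup F)\otimes v$ is smaller than the distance between any two disjoint members of $\U$. The sets $I_v(U)$, for $U\in F$, all meet $(\bigcup F)\otimes v$, so they intersect pairwise. This proves (2).

Finally, since $G$ is finitely generated, we can make $K_0$ connected by adding finitely many orbits of edges. For every added edge $\{U,U'\}$, add also the edges $\{I_v(U),I_v(U')\}$ for all $v\in\bigcup_n\bim^n$, whenever the two vertices are different. By (2), only finitely many values of $n$ give new edges, and each value gives finitely many orbits. Let $K$ be the resulting complex. The maps $I_x$ remain simplicial. The new edges lie in no triangles, so they only add isolated vertices to the links of vertices. Hence $K$ has flag links, and $\dim K\le d$ because $d\ge1$.
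\end{proof}

\section{Functorial hyperbolization}

If $\wt K$ is a covering graph of the $1$-skeleton of a simplicial complex $K$, then a \emph{cell over a simplex $\sigma$} is a connected component of the preimage in $\wt K$ of the $1$-skeleton of $\sigma$.

\begin{theorem}\label{th:hyperbolization}
To every connected simplicial complex $K$ one can assign a connected regular covering $\wt K$ of its $1$-skeleton so that the following holds.
\begin{enumerate}
\item Every simplicial map $K\arr K'$ lifts to a map $\wt K\arr\wt K'$.
\item The cells are finite graphs. The isomorphism type of a cell over $\sigma$ depends only on $\dim\sigma$.
\item Suppose that $K$ is locally finite, finite-dimensional, and has flag links. Then the cells are the vertices of a locally finite $\CAT(0)$ cube complex $Y$ with $\dim Y=\dim K$. The lifts of the automorphisms of $K$ act on $Y$, and they preserve a piecewise hyperbolic $\CAT(-1)$ metric.
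\end{enumerate}
\end{theorem}

\subsection{A family of finite groups}

For a finite set $S$, let $F(S)$ be the free product of the groups of order two generated by the elements of $S$. Call a homomorphism $F(S)\arr F(S')$ \emph{admissible} if it maps every generator to a generator or to $1$. The next proposition adapts the method of amalgamation chains from~\cite{otto} so as to obtain property (1).

\begin{proposition}\label{pr:groups}
There are finite groups $Q(S)=F(S)/N(S)$, with $N(S)$ trivial for $|S|\le1$, such that:
\begin{enumerate}
\item every admissible homomorphism $F(S)\arr F(S')$ maps $N(S)$ into $N(S')$;
\item if $A,B,C,D\subset Q(S)$ are left cosets of subgroups generated by subsets of $S$, and $A\cap B$, $B\cap C$, $C\cap D$, $D\cap A$ are non-empty, then $A\cap C$ or $B\cap D$ is non-empty.
\end{enumerate}
\end{proposition}

\begin{proof}
Property (1) implies that, for $\alpha\subset S$, the group $Q(\alpha)$ embeds in $Q(S)$ as a retract, where the retraction kills $S\setminus\alpha$. Applying this retraction, we see that $Q(\alpha)\cap Q(\beta)=Q(\alpha\cap\beta)$ for $\alpha,\beta\subset S$.

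Let $n\ge2$, and suppose that the groups are defined and satisfy (1) for all sets of size less than $n$. For such a set $\alpha$, a \emph{block of type $\alpha$} is a copy of the Cayley graph of $Q(\alpha)$, with edges $\{g,gs\}$ labeled by $s\in\alpha$. A \emph{$\beta$-component} of a labeled graph is a component of the subgraph obtained by deleting the edges with labels outside $\beta$. The $\beta$-components of a block of type $\alpha$ are blocks of type $\alpha\cap\beta$. Inside a block, a non-empty intersection of a $\beta$-component and a $\beta'$-component is a single $(\beta\cap\beta')$-component.

Let $|S|=n$. A \emph{chain over $S$} is a labeled graph $A\cup B\cup C$, where $A,B,C$ are blocks of types $\alpha_1,\alpha_2,\alpha_3\subsetneq S$ such that:
\begin{itemize}
\item $A\cap C=\emptyset$;
\item $A\cap B$ is an $(\alpha_1\cap\alpha_2)$-component of both $A$ and $B$;
\item $B\cap C$ is an $(\alpha_2\cap\alpha_3)$-component of both $B$ and $C$.
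\end{itemize}
We allow $A$, $C$, or both to be absent. There are finitely many chains up to isomorphism. Each vertex of a chain lies on at most one edge with a given label. So $F(S)$ acts on the vertices from the right: $s$ moves a vertex along its edge labeled $s$, and fixes it if there is no such edge.

Define $N(S)$ as the set of elements that act trivially on every chain over $S$ and are mapped into $N(S')$ by every admissible homomorphism $F(S)\arr F(S')$ with $|S'|<n$. It is a normal subgroup of finite index.

We check that $N(\beta)\subset N(S)$ for $\beta\subsetneq S$. We may assume that $|\beta|\ge2$. The condition on homomorphisms holds by induction. Consider a $\beta$-component of a chain $A\cup B\cup C$ over $S$. If it misses $B$, it is a single block. Otherwise it contains a $\beta$-component $B'$ of $B$. The intersection $B'\cap A$ is empty or is one $(\beta\cap\alpha_1\cap\alpha_2)$-component. In the latter case it lies in a unique $\beta$-component $A'$ of $A$, and $A'\cap B=B'\cap A$. The same applies to $C$. So the component is a union $A'\cup B'\cup C'$ of at most three blocks of types $\beta\cap\alpha_i$, glued as in a chain. If one of these blocks has type $\beta$, it is the whole component. If not, the component is a chain over $\beta$. In both cases $N(\beta)$ acts trivially on it.

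Now let $\theta:F(S)\arr F(S')$ be admissible, with $|S|,|S'|\le n$, and let $S''$ be the set of generators in $\theta(S)$. If $|S''|<n$, then $\theta(N(S))\subset N(S'')\subset N(S')$. If $|S''|=n$, then $\theta$ just renames the generators, and the definition is invariant under renaming. This completes the induction and proves (1).

Let us prove (2), which is obvious for $|S|\le1$. Let the cosets have types $\alpha_1,\ldots,\alpha_4$, and suppose that $A\cap C=B\cap D=\emptyset$. Then all $\alpha_i$ are proper subsets, and $A\cup B\cup C$ is a chain over $S$. Choose points in $D\cap A$, $A\cap B$, $B\cap C$, $C\cap D$. Choose $w_i\in F(\alpha_i)$ leading in $Q(S)$ from each of these points to the next one, cyclically. Then $w_1w_2w_3w_4\in N(S)$, so this product acts trivially on the chain. In the chain, $w_1w_2w_3$ moves the first point into $C\cap D$. This set misses $A$ and $B$, so it is invariant under $F(\alpha_4)$. Hence $w_4$ cannot return the point to $A$, which is a contradiction.
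\end{proof}

\subsection{Cells}

Let $\sigma$ be a finite non-empty set. Put $Q_\sigma=Q(S)$, where $S$ is the set of two-element subsets of $\sigma$. A \emph{path in $\sigma$} is a sequence $\gamma=(u_0,\ldots,u_n)$ of elements of $\sigma$. Its \emph{value} is
\[[\gamma]=\{u_0,u_1\}\{u_1,u_2\}\cdots\{u_{n-1},u_n\}\in Q_\sigma,\]
where $\{u,u\}$ is read as $1$. By Proposition~\ref{pr:groups}(1), every map $\theta:\sigma\arr\tau$ induces a homomorphism $\theta:Q_\sigma\arr Q_\tau$ with $\theta[\gamma]=[\theta\gamma]$.

Consider the graph on $\sigma\times Q_\sigma$ in which $(u,g)$ is joined to $(u',g\{u,u'\})$ for $u'\ne u$. Let $C_\sigma$ be a connected component of it. This is a finite regular covering of the complete graph on $\sigma$. A closed path lifts to a closed path if and only if its value is trivial. For non-empty $\tau\subset\sigma$, a \emph{face of type $\tau$} is a component of the preimage in $C_\sigma$ of the complete graph on $\tau$. It is a \emph{facet} if $|\tau|=|\sigma|-1$.

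\begin{lemma}\label{lem:faces}
\begin{enumerate}
\item A non-empty intersection of faces of types $\tau$ and $\tau'$ is a face of type $\tau\cap\tau'$.
\item Pairwise intersecting faces have a common vertex.
\item If $A,B,C,D$ are facets and $A\cap B$, $B\cap C$, $C\cap D$, $D\cap A$ are non-empty, then $A\cap C$ or $B\cap D$ is non-empty.
\end{enumerate}
\end{lemma}

\begin{proof}
For $l\in\tau$, let $\theta_{\tau,l}:\sigma\arr\tau$ fix $\tau$ and send all other elements to $l$. This map preserves triviality of values. So, for every face $A$ of type $\tau$, it lifts to a retraction $r:C_\sigma\arr A$. Let $B$ be a face of type $\tau'\ni l$ containing a vertex $p$ of $A$. Since $\theta_{\tau,l}(\tau')=\tau\cap\tau'$, the set $r(B)$ lies in the face of type $\tau\cap\tau'$ through $p$. In particular,
\begin{equation}\label{eq:retraction}
r(B)\subset A\cap B.
\end{equation}
If $A$ and $B$ intersect, we can choose $l\in\tau\cap\tau'$. As $r$ fixes $A\cap B$, we get (1).

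By (1) and induction, it suffices to prove (2) for three faces $A,B,C$, of types $\tau_1,\tau_2,\tau_3$. If there is $l\in\tau_1\cap\tau_2\cap\tau_3$, then $r(B\cap C)\subset A\cap B\cap C$ by~\eqref{eq:retraction}, and we are done. Otherwise there is a map $\theta:\sigma\arr\{1,2,3\}$ with $i\notin\theta(\tau_i)$ for each $i$. Take a closed path in $C_\sigma$ made of a path in $A$, a path in $B$, and a path in $C$. Its projection to $\sigma$ has trivial value. The image of this projection under $\theta$ goes from $2$ to $3$ inside $\{2,3\}$, then to $1$ inside $\{1,3\}$, and then to $2$ inside $\{1,2\}$. Its value is a product of three different generators. This is not trivial, as the retraction onto one generator shows. The contradiction proves (2).

Statement (3) is obvious if $|\sigma|\le2$, so let $|\sigma|\ge3$. The second coordinates of the vertices of a face of type $\tau$ lie in one left coset of $Q_\tau$. By Proposition~\ref{pr:groups}(2), we may assume that the cosets of $A$ and $C$ intersect. Let $\tau_1,\tau_3$ be the types of $A,C$, and choose $l\in\tau_1\cap\tau_3$. Join a vertex of $A$ over $l$ to a vertex of $C$ over $l$ by a path, and let $\gamma$ be its projection to $\sigma$. Then $g=[\gamma]$ is equal to $g_1g_3$ for some $g_i\in Q_{\tau_i}$. The maps $\theta_i=\theta_{\tau_i,l}$ commute, and $\theta_i$ fixes $Q_{\tau_i}$. Hence
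\[\theta_1(g)=g_1\theta_1(g_3),\qquad\theta_1\theta_3(g)=\theta_3(g_1)\theta_1(g_3),\qquad\theta_3(g)=\theta_3(g_1)g_3,\]
and therefore
\[g=\theta_1(g)\cdot(\theta_1\theta_3(g))^{-1}\cdot\theta_3(g).\]
So $\gamma$ has the same value as a loop at $l$ in $\tau_1$ followed by a loop at $l$ in $\tau_3$. Lifting these two loops, we get a path in $A$ followed by a path in $C$. Thus $A\cap C\ne\emptyset$.
\end{proof}

Let $L_\sigma$ be the nerve of the family of facets of $C_\sigma$. A proper face of type $\tau$ lies in exactly one facet of type $\sigma\setminus\{u\}$ for each $u\notin\tau$. By Lemma~\ref{lem:faces}(1), it is the intersection of these facets, and the proper faces correspond bijectively to the simplices of $L_\sigma$. By (2) and (3), \emph{$L_\sigma$ is a flag complex without induced cycles of length four.}

\subsection{The cube complex}

\begin{proof}[Proof of Theorem~\ref{th:hyperbolization}]
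Call a closed edge path in $K$ a \emph{relator} if it lies in a simplex and has trivial value there. Let $\wt K$ be the covering of the $1$-skeleton corresponding to the normal subgroup generated by the relators. Simplicial maps send relators to relators, which proves (1).

Any retraction of the vertex set of $K$ onto a simplex $\sigma$ is a simplicial map $K\arr\sigma$. Applying it, we see that a closed path in $\sigma$ lifts to a closed path in $\wt K$ only if its value is trivial. So every cell over $\sigma$ is isomorphic to $C_\sigma$ as a covering, and the cells contained in it are its faces. This proves (2).

A cell over $\tau$ lies in exactly one cell over each simplex containing $\tau$. So for cells $a\subset b$ over $\tau\subset\sigma$, the set $[a,b]$ of intermediate cells is isomorphic to the lattice of subsets of $\sigma\setminus\tau$. Let $Y$ be the cube complex with one cube for each interval $[a,b]$, the faces of a cube being its subintervals. It is locally finite, and $\dim Y=\dim K$. The cubes containing a cell $b$ over $\sigma$ are the intervals $[a,c]$ with $a\subset b\subset c$. Hence the link of $b$ in $Y$ is the join
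\begin{equation}\label{eq:link}
L_\sigma*\mathrm{Lk}(\sigma,K),
\end{equation}
which is a flag complex.

The cells over vertices and edges span a subdivided copy of $\wt K$ in $Y$. For a cell $b$, the union $Y_b$ of the cubes $[a,b]$ is contractible and contains the connected graph $b$. Join each cell $a$ to a vertex of $\wt K$ by a path in $Y_a$. An edge $[a,b]$ of $Y$, extended by these paths at both ends, is homotopic in $Y_b$ to a path in $\wt K$. So $Y$ is connected and $\pi_1(\wt K)\arr\pi_1(Y)$ is onto. But $\pi_1(\wt K)$ is generated by conjugates of loops lying in cells, and these loops are contractible in $Y$. Hence $Y$ is simply connected. It is $\CAT(0)$ by Gromov's link condition~\cite[Chapter~II.5]{bh}.

We define the hyperbolic metric in the manner of Gromov and Moussong. Fix a small $\epsilon>0$. Let $b$ be a cell over $\sigma$, and let $p\in b$ be a vertex over $u\in\sigma$. Identify the cube $[p,b]$ with $[0,\epsilon]^{\sigma\setminus\{u\}}$ in the Klein model of hyperbolic space. The cell over $\tau\ni u$ is placed at the corner whose non-zero coordinates are indexed by $\tau\setminus\{u\}$. Permutations of the coordinates are isometries, so the metric induced on a face $[a,c]$ does not depend on the choice of $p\in a$ and $b\supset c$. We get a piecewise hyperbolic metric with finitely many shapes, invariant under all lifts of automorphisms of $K$.

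Consider the corner of $[p,b]$ corresponding to $\tau$. If $j\notin\tau$, then the reflection in the $j$th coordinate hyperplane fixes this corner, reverses the direction of the $j$th edge, and fixes the other edges. So the $j$th edge is orthogonal to all the others. The edges indexed by $\tau\setminus\{u\}$ form equal angles with each other. These angles depend only on $|\tau|$ and $\epsilon$, and tend to $\pi/2$ as $\epsilon\to0$.

Thus~\eqref{eq:link} is a spherical join. In $\mathrm{Lk}(\sigma,K)$ all edges have length $\pi/2$, so this flag complex is $\CAT(1)$. In $L_\sigma$ all simplices are regular, with edge length close to $\pi/2$. A finite flag complex without induced cycles of length four is $\CAT(1)$ in every such metric with edge length sufficiently close to $\pi/2$, by results of Gromov and Moussong, see~\cite[Section~I.6]{davis}. Only finitely many complexes $L_\sigma$ occur, so one $\epsilon$ works for all of them. A spherical join of $\CAT(1)$ spaces is $\CAT(1)$. By the link condition, $Y$ is $\CAT(-1)$, see~\cite[Chapters~II.3 and~II.5]{bh}.
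\end{proof}

\section{Dimension of contracting covers}

\subsection{A bound on the dimension of the limit space}

\begin{theorem}\label{th:lower}
Let $(H,\cov)$ be a contracting self-similar group.
\begin{enumerate}
\item If $\vcd H<\infty$, then $\dim\J_H\le\vcd H$.
\item If $H$ has a co-compact classifying space for proper actions, then $\dim\J_H\le\asdim H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Denote by $d$ the right-hand side of the inequality, which we may assume finite. Let $E$ be a finite-dimensional classifying space for proper actions, co-compact in case (2).

We check the hypothesis of Theorem~\ref{th:gorenstein}. In case (1) it follows from Shapiro's lemma, since a free module is co-induced from a torsion-free subgroup of finite index. In case (2), the cohomology of $H$ commutes with direct sums, and $H^k(H;\Z H)=H^k_c(E;\Z)$. The latter vanishes for $k>d$ by the usual argument. Namely, $E$ has a uniformly bounded open cover of order at most $d+1$. Since $E$ is uniformly contractible, its identity map factors, up to proper homotopy, through the nerve of this cover.

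Fix $k>d$ and a closed set $A\subset\J_H$. By Alexandroff's theorem, it is enough to show that every class $\alpha\in\check H^k(\J_H,A;\Z)$ is zero. We will pull $\alpha$ back from a complex built out of $E$, where it has a primitive vanishing near $A$.

\emph{A universal primitive.} Let $\X=\X_H$. By the universal property of $E$, there is an equivariant map $\psi:\X\arr E$. Its image lies in a co-compact invariant subcomplex $E_0$. The projection of $C_k(E)$ onto $C_k(E)/\partial C_{k+1}(E)$ is an equivariant cocycle. By Theorem~\ref{th:gorenstein}, it is a coboundary. The modules $C_{k-1}(E_0)$ and $C_k(E_0)$ are finitely presented. So there exist a co-compact invariant subcomplex $E_1\supset E_0$ and an equivariant homomorphism
\[b:C_{k-1}(E_0)\arr C_k(E_1)/\partial C_{k+1}(E_1)\]
such that $b\circ\partial$ is the natural map on $C_k(E_0)$. Consequently, every equivariant $k$-cocycle $c$ on $E_1$ restricts on $E_0$ to the coboundary of $c\circ b$.

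Let $\M_n$ be the quotient of $E_1\times\alb^n$ by the relation $(y\cdot h,v)\sim(y,h(v))$. Let $\M^0_n\subset\M_n$ be the image of $E_0\times\alb^n$. These are finite CW complexes. The cellular cochains of $\M_n$ are the equivariant cochains on $E_1$ with values in $\Z^{\alb^n}$. By (L2), $\J_H$ is the analogous quotient of $\X\times\alb^n$. So $\psi$ induces a map $\psi_n:\J_H\arr\M^0_n$.

\emph{Factoring $\alpha$ through $\M_n$.} Write $\alpha=f^*\beta$, where $f:\J_H\arr T$ is a map to a finite polyhedron, $f$ sends a neighborhood of $A$ to a base point $*$, and $\beta\in H^k(T,*;\Z)$. Embed $T$ in a Euclidean space, and let $r$ be a retraction of a neighborhood onto $T$. We regard $f$ as an invariant function on $\X$, and denote by $\wt A$ the preimage of $A$ in $\X$.

Choose a compact set $C\subset\X$ with $C\cdot H=\X$, and a point $\xi_0\in C$. Choose a finite subcomplex $D_0\subset E_0$ containing $\psi(C)$. Choose a finite subcomplex $D\subset E_1$ that contains $D_0$, satisfies $D\cdot H=E_1$, and supports a representative of $b(e)$ for every $(k-1)$-cell $e$ of $D_0$. Choose a compactly supported continuous function $\rho\ge0$ on $E_1$ with $\sum_h\rho(y\cdot h^{-1})=1$ for all $y$. Let $C'$ be the union of $C$ and the finite set of points $\xi_0\cdot h$ such that $\rho(y\cdot h^{-1})\ne0$ for some $y\in D$.

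By (L3), we can fix $n$ such that, for every $v\in\alb^n$:
\begin{itemize}
\item the convex hull of $f(C'\otimes v)$ lies in the domain of $r$;
\item $f(C'\otimes v)=\{*\}$ whenever $C\otimes v$ meets $\wt A$.
\end{itemize}
Define
\[f_n(y,v)=r\Bigl(\sum_{h\in H}\rho(y\cdot h^{-1})\,f(\xi_0\cdot h\otimes v)\Bigr).\]
The sum takes the same value at $(y\cdot h,v)$ and $(y,h(v))$. For $y\in D$ it lies in the convex hull of $f(C'\otimes v)$. So $f_n:\M_n\arr T$ is well defined. Every point of $\J_H$ is the image of some $\xi\otimes v$ with $\xi\in C$ and $v\in\alb^n$, and $f(\xi\otimes v)$ lies in the same convex hull. Hence linear interpolation followed by $r$ is a homotopy between $f$ and $f_n\circ\psi_n$ that is stationary on $A$.

\emph{Vanishing of $\alpha$.} Let $V$ be the set of $v\in\alb^n$ such that $C\otimes v$ meets $\wt A$. Let $A^0_n\subset\M^0_n$ and $A_n\subset\M_n$ be the images of $D_0\times V$ and $D\times V$. They are subcomplexes, $\psi_n(A)\subset A^0_n\subset A_n$, and $f_n=*$ on $A_n$. Represent $f_n^*\beta\in H^k(\M_n,A_n;\Z)$ by a cellular cocycle $c$ vanishing on $A_n$. Its restriction to $\M^0_n$ is the coboundary of $c\circ b$. By the choice of $D$, the cochain $c\circ b$ vanishes on $A^0_n$. So $f_n^*\beta$ restricts to zero in $H^k(\M^0_n,A^0_n;\Z)$, and $\alpha=\psi_n^*f_n^*\beta=0$.
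\end{proof}

\subsection{Covers of minimal dimension}

\begin{theorem}\label{th:main}
Let $(G,\bim)$ be a finitely generated contracting self-similar group, and let $d\ge1$. The following are equivalent.
\begin{enumerate}
\item $\dim\J_G\le d$.
\item $(G,\bim)$ has a contracting cover that acts properly and co-compactly on a $\CAT(0)$ cube complex of dimension at most $d$, preserving a piecewise hyperbolic $\CAT(-1)$ metric on it.
\item $(G,\bim)$ has a Gromov hyperbolic contracting cover $H$ with $\asdim H\le d$.
\item $(G,\bim)$ has a contracting cover $H$ with $\vcd H\le d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each of (3) and (4) implies (1), by Theorem~\ref{th:lower} and~\eqref{eq:samelimit}.

Let $H$ be a cover as in (2). It is hyperbolic, since it acts properly and co-compactly on a $\CAT(-1)$ space. The asymptotic dimension of a $\CAT(0)$ cube complex is at most its dimension~\cite{wright}, which gives (3). By Agol's theorem~\cite{agol}, a hyperbolic group acting properly and co-compactly on a $\CAT(0)$ cube complex is virtually special. Hence $H$ has a torsion-free subgroup of finite index~\cite{haglundwise}. This subgroup acts freely on a contractible complex of dimension at most $d$, which gives (4).

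It remains to deduce (2) from (1). Take $K$ and $I_x$ from Theorem~\ref{th:model}, and then $\wt K$ and $Y$ from Theorem~\ref{th:hyperbolization}.

Let $H$ be the group of pairs $(g,\wt g)$, where $g\in G$ and $\wt g$ is an automorphism of $\wt K$ lifting the action of $g$. We let $H$ act on $\wt K$ from the right. The projection $H\arr G$ is onto, and its kernel $\Lambda$ is the deck group of $\wt K$. There are finitely many $H$-orbits of vertices of $\wt K$, and the stabilizer of a vertex embeds into the $G$-stabilizer of its image in $K$. So $H$ acts properly and co-compactly on the connected locally finite graph $\wt K$. In particular, it is finitely generated. The cells are finite, and each vertex lies in finitely many of them. Hence the action on $Y$ is also proper and co-compact.

Let $\cov$ be the set of pairs $z=(x,\wt I)$, where $x\in\bim$ and $\wt I:\wt K\arr\wt K$ is a lift of $I_x$. We write $y\otimes z$ for $\wt I(y)$. If $h_1,h_2\in H$ project to $g_1,g_2\in G$, put
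\[h_1\cdot z\cdot h_2=\bigl(g_1\cdot x\cdot g_2,\ y\mapsto\wt I(y\cdot h_1)\cdot h_2\bigr).\]
This is an element of $\cov$ by Theorem~\ref{th:model}(1), and the two actions commute. Lifts of $I_x$ exist by Theorem~\ref{th:hyperbolization}(1). Since the covering is connected and regular, the right action of $\Lambda$ on them is simply transitive. It follows that the right action of $H$ on $\cov$ is free and that $\cov/H\arr\bim/G$ is a bijection. So $(H,\cov)$ is a cover of $(G,\bim)$.

Let us show that it is contracting. We use the graph distance on $\wt K$. Let $D\ge1$ be an integer bounding the diameters of the cells. There are finitely many $G$-orbits of edge paths of length at most $2D$ in $K$. By Theorem~\ref{th:model}(2), there is $n$ such that every $I_v$, for $v\in\bim^n$, maps each of these paths into a simplex. Its lifts therefore map each path of length at most $2D$ in $\wt K$ into a cell. Cutting a geodesic into such paths, we get
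\[\dist(y\otimes v,y'\otimes v)\le\tfrac12\dist(y,y')+D\]
for all vertices $y,y'$ of $\wt K$ and all $v\in\cov^n$.

Fix a vertex $t$ of $\wt K$ and a basis $\alb$ of $\cov$. Put $\|h\|=\dist(t,t\cdot h)$ and $c=\max_{v\in\alb^n}\dist(t,t\otimes v)$. Since $(t\cdot h)\otimes v=(t\otimes h(v))\cdot h|_v$, we have
\[\|h|_v\|\le\tfrac12\|h\|+D+2c\qquad\text{for all }h\in H,\ v\in\alb^n.\]
So the sections of any $h$ in sufficiently long words of length divisible by $n$ belong to the finite set $\{h':\|h'\|\le2D+4c+1\}$. Adding to this set the sections of its elements in words of length less than $n$, we get a finite set satisfying the definition of a contracting group.
\end{proof}

\begin{corollary}
Every finitely generated faithful contracting group $G$ is the faithful quotient of a contracting hyperbolic virtually special group. If $\dim\J_G\ge1$, then
\[\dim\J_G=\min\asdim H=1+\min\dim\partial H=\min\vcd H.\]
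The first two minima are taken over the hyperbolic contracting covers, and the last over the virtually torsion-free contracting covers. One cover attains all three.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} with $d=\max\{1,\dim\J_G\}$, and then Theorem~\ref{th:lower}. For hyperbolic groups, $\asdim H=1+\dim\partial H$ by~\cite{bl}.
\end{proof}

\section{Examples}

\begin{example}
For $d=1$ the cube complex is a tree, so the cover is virtually free. Conversely, a virtually free group has $\vcd\le1$. Thus Theorem~\ref{th:main} contains~\cite[Theorem~4.4]{nek:dim}. The construction in~\cite{nek:dim} produces a cover of some power $(G,\bim^m)$, while ours covers $(G,\bim)$ itself.
\end{example}

\begin{example}\label{ex:torus}
The iterated monodromy group of the doubling map of $\R^2/\Z^2$ is $\Z^2=\langle a,b\rangle$. It acts on words over $\{0,1\}^2$ by the recursion
\begin{alignat*}{2}
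a\cdot(0,j)&=(1,j),&\qquad a\cdot(1,j)&=(0,j)\cdot a,\\
b\cdot(i,0)&=(i,1),&\qquad b\cdot(i,1)&=(i,0)\cdot b.
\end{alignat*}
Read these formulas in the free group. The commutator $c=a^{-1}b^{-1}ab$ fixes all letters. Its section at $(1,1)$ is $c$, and its other sections are trivial. So the recursion descends to the Fuchsian group $H_k=\langle a,b\mid c^k\rangle$ for every $k\ge2$.

This is the fundamental group of the torus with a cone point of order $k$ at the fixed point of the doubling map. The inverse branches of the doubling map lift to the universal covering of this orbifold, where they halve the lengths of curves in the pulled-back flat metric. Hence $H_k$ is a hyperbolic contracting cover of $\Z^2$. Its boundary is a circle, so it has the least possible dimension.
\end{example}

\begin{example}\label{ex:torsion}
Torsion cannot be avoided in the previous example. Let $H$ be a torsion-free contracting cover of $\Z^2$. Denote by $a,b$ lifts of the generators and by $c$ their commutator. It acts trivially on the tree and has finitely many different sections.

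Suppose that a section $h$ of $c$ satisfies $h|_v=h$ for a non-empty word $v$. Then $h^j|_v=h^j$ for all $j$. So all powers of $h$ lie in the finite set $\mathcal N$, and $h=1$. It follows that $c|_v=1$ for all words $v$ of some length $n$. Then the images of $a$ and $b$ in $\mathsf{Symm}(\alb^n)\ltimes H^{\alb^n}$ commute. For $v\in\alb^n$, the elements $a^{2^n}|_v$ and $b^{2^n}|_v$ therefore commute, and they project to the generators of $\Z^2$. So $H$ contains $\Z^2$ and is not hyperbolic.
\end{example}

\end{document}
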